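\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathtools,hyperref}

\newtheorem{mTheorem}{Theorem}
\newtheorem{mCorollary}[mTheorem]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{mydef}[Theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\C}[1]{\mathcal{#1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Finite commutator width for cocompact lattices from cubic division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
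Let $D$ be a central division algebra of degree three over $\Q$. The congruence subgroups of $\SL_1(D)$ are cocompact lattices in $\SL_3(\R)$. This paper shows unconditionally that they have finite commutator width, which answers a question of Burger and Monod for these lattices. Further, the width of the commutators of such a lattice with a normal congruence subgroup is bounded independently of the level. These lattices have no root elements and are not boundedly generated. The proof instead uses the distribution of units in cubic fields.
\end{abstract}

\maketitle

\section*{Introduction}

Building on work of K\k{e}dra, Libman and Martin \cite{KLM}, Trost \cite{Trost} gave explicit bounds for the diameters of conjugation invariant word norms on arithmetic symplectic groups. He also conjectured that the conjugates of root elements of a given level generate their group in a number of steps that does not depend on the level. Results of this kind rest on bounded generation by root elements, due to Carter and Keller \cite{CK} and Tavgen \cite{Tavgen}.

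This leaves the question whether such boundedness comes from root elements or from higher rank itself. Cocompact lattices are the test case, because they have no root elements and are not boundedly generated \cite{CRRZ}. The most basic conjugation invariant norm is the commutator length. Burger and Monod \cite{BM} showed that its stabilization vanishes on higher rank lattices and asked whether the commutator length itself is bounded. Beyond Chevalley groups, bounded generation is known for certain isotropic groups \cite{ER,AM25}. For cocompact lattices, Avni and Meiri \cite{AM} proved finite width of conjugacy classes and words for many spin groups in at least $17$ variables, assuming the generalized Riemann hypothesis.

All of these groups have a large supply of algebraic subgroups. In this paper we treat the opposite extreme, in the smallest possible rank. Let $D$ be a central division algebra of degree three over $\Q$, for example the cyclic algebra $(\Q(\cos\frac{2\pi}{7})/\Q,\sigma,2)$. The congruence subgroups of $\SL_1(D)$ are cocompact lattices in $\SL_3(\R)$, and every proper connected $\Q$-subgroup of $\SL_1(D)$ is a torus.

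\begin{mTheorem}\label{main}
Let $D$ be a central division algebra of degree three over $\Q$ and let $\Delta$ be a congruence subgroup of $\SL_1(D)$. Then there is a $w\in\mathbb N$ such that for every congruence subgroup $N$ that is normal in $\Delta$,
\begin{enumerate}
\item $[\Delta,N]$ is a congruence subgroup and
\item every element of $[\Delta,N]$ is a product of $w$ commutators $[\delta,x]$ with $\delta\in\Delta$, $x\in N$.
\end{enumerate}
In particular, $\Delta$ has finite commutator width.
\end{mTheorem}

We know of no earlier result on finite width for these lattices. The independence of $w$ from $N$ is an anisotropic counterpart of the independence of the level in Trost's conjecture. Avni and Meiri \cite{AM19} asked whether words have finite width in cocompact higher rank lattices, and we obtain the following case of their question.

\begin{mCorollary}\label{words}
Let $\Delta$ be as in Theorem~\ref{main} and let $v$ be a word such that every group satisfying the law $v=1$ is solvable, for instance an outer commutator word, $x^2$ or $x^3$. Then $v$ has finite width in $\Delta$.
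\end{mCorollary}

We do not prove that all conjugation invariant norms on $\Delta$ are bounded. This is discussed in the closing remarks.

As in the work of Carter, Keller and Paige \cite{Morris} and of Avni and Meiri \cite{AM}, we treat finite width as a congruence subgroup problem for an ultrapower. The main difficulty is to show that a character of the ultrapower is invariant under conjugation by rational elements. This is usually deduced from commuting subgroups. Here the only commuting pairs are pairs of units in a cubic field. An element $t$ is one unit of $\Q(t)$, and higher rank provides a second unit, for which there is no formula. We show that for a positive proportion of all $t$ in a deep congruence subgroup, some unit of $\Q(t)$ is not a square modulo the level. Sets of positive density generate subgroups of bounded index, and this replaces bounded generation.

The statement about units is proven by counting pairs of unimodular ternary quadratic forms. The counting method, which combines Bhargava's averaging with equidistribution on symmetric varieties, is that of Shankar, Siad and Swaminathan \cite{SSS}, who used it to study class groups of the same family of fields. The later steps adapt three known devices: the use of two primes with coprime exponents \cite{BMS,CK}, the computation of a central extension from commuting rational pairs \cite{AM}, and the use of multinorm equations to study commutators in $\SL_1(D)$ \cite[Section~9.2]{PR}.

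There are six sections. The first fixes notation and recalls counting results. The second concerns units of cubic fields, and the third turns this into a density statement in the lattice. In the fourth section we prove that characters of the ultrapower are invariant under rational conjugation, and in the fifth we extend them to a group of rational points. The last section studies commutators in that group and finishes the proofs.

\section{Definitions}

We write $[x,y]=xyx^{-1}y^{-1}$. A \emph{character} is a homomorphism to $\R/\Z$. Let $G=\SL_1(D)$, let $\C O$ be a maximal order of $D$ and set
\[
\Gamma:=G(\Q)\cap\C O,\qquad \Gamma(q):=\Gamma\cap(1+q\C O).
\]
A \emph{congruence subgroup} is the intersection of $G(\Q)$ with a compact open subgroup of $G(\A_f)$. For a suitable $\C O$, it lies between some $\Gamma(q)$ and $\Gamma$.

Let $d$ be the product of the primes that divide $6$ or ramify in $D$. We identify $D\otimes\R$ with $M_3(\R)$, and $\C O\otimes\Z_p$ with $M_3(\Z_p)$ for $p\nmid d$. Let $K(q)=\prod_pK_p(q)$ be the group of norm one elements of $\C O\otimes\hat\Z$ that are congruent to $1$ modulo $q$, and put $K_p=K_p(1)$.

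We use the following facts from \cite{PR,Reiner} without further reference. The group $G(\Q)$ is dense in $G(\A_f)$ (strong approximation). All left ideals of $\C O$ are principal and all maximal orders are conjugate. A cubic field embeds in $D$ precisely if it remains a field over $\Q_p$ for all ramified $p$.

On the real $3\times3$ matrices of rank two, let $\nu$ be a positive multiple of the Leray measure, that is, of Lebesgue measure divided by $d(\det)$. It is invariant under left and right multiplication by $\SL_3(\R)$. Let $\nu'$ be the Leray measure on the symmetric matrices of rank two. Let $\C Y$ be the set of symmetric matrices in $M_3(\Z)$ of determinant $-1$. Below, a \emph{test function} is a non-negative continuous function with compact support in the set of (symmetric) matrices of rank at least two.

\begin{Theorem}[\cite{EM,Mau,BO}]\label{counting}
For a suitable normalization of $\nu$ and absolute constants $C,\eta>0$, the following holds.
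\begin{enumerate}
\item For each subgroup $\Lambda\subset\Gamma$ of finite index and each test function $\varphi$,
\[
\lim_{X\to\infty}[\Gamma:\Lambda]X^{-6}\sum_{t\in\Lambda}\varphi(t/X)=\int\varphi\,d\nu.
\]
\item For each $m\in\mathbb N$, each residue class $\C C\subset\C Y$ modulo $m$ and each test function $\varphi$,
\[
\limsup_{X\to\infty}X^{-3}\sum_{B\in\C C}\varphi(B/X)\leq Cm^{-5}\int\varphi\,d\nu'.
\]
\item For $1\leq y\leq X^\eta$, there are $O(X^3)$ matrices $B\in\C Y$ with $|b_{ij}|\leq Xy^{i+j-4}$ for all $i,j$.
\end{enumerate}
\end{Theorem}

Part (1) is in \cite{Mau}. We explain how (2) and (3) follow from the references. The set $\C Y$ consists of two $\SL_3(\Z)$-orbits. By \cite{EM}, applied to the principal congruence subgroup of level $m$, each orbit equidistributes, and all of its residue classes modulo $m$ receive the same share. There are $\gg m^5$ such classes, because $|\SL_3(\Z/m)|\gg m^8$ and the stabilizers have order $O(m^3)$. This gives (2).

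For (3), note that the box is the image of a cube under $\diag(y^{-1},1,y)$, so it meets $\{\det=-1\}$ in a set of volume $O(X^3)$. Moving it by elements within distance $y^{-2}$ of the identity enlarges it by a bounded factor. Average the count against a bump function on this neighborhood and unfold. The Sobolev norms of the bump function are $y^{O(1)}$, so the effective equidistribution of translates of symmetric orbits \cite{BO} bounds the count by $O(X^3+y^{O(1)}X^{3-\kappa})$ for some $\kappa>0$. Compare \cite{SSS}.

\section{Cubic fields generated by a unit}\label{sec_fields}

In this section, $V$ is a set of $M$ primes not dividing $d$, $P$ is their product and $Q$ is a multiple of $dP^2$.

\begin{mydef}
A polynomial $f=x^3-ax^2+bx-1\in\Z[x]$ has \emph{level $Q$} if
\[
g(x):=Q^{-3}f(1+Qx)=x^3-\alpha x^2+\beta x-\gamma
\]
has integer coefficients. We write $L=\Q[x]/(f)$, let $t\in L$ be the class of $x$ and put $s=(t-1)/Q$, so that $g(s)=0$.
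\end{mydef}

The condition $f(0)=-1$ says that $\alpha=-Q\beta-Q^2\gamma$. So these polynomials are parametrized by $(\beta,\gamma)\in\Z^2$, and $(a,b)$ runs through a coset of a lattice of covolume $Q^5$. For $p\mid Q$ we have $g\equiv x^3+\beta x-\gamma\pmod p$. The proportion of $g$ that have three distinct roots modulo every $p\in V$ is therefore
\[
\sigma:=\prod_{p\in V}\frac{(p-1)(p-2)}{6p^2}\geq(2/25)^M.
\]
Fix a compact rectangle $\C B\subset\{(a,b)\in\R^2\mid a^2>4b,\ b\neq0\}$. We say that $f$ \emph{lies in the box} if $(a/X,b/X^2)\in\C B$. For large $X$ such an $f$ has three real roots. Put
\[
n(X):=\sigma\,{\rm area}(\C B)\,Q^{-5}X^3.
\]
All limits are taken as $X\to\infty$ with $V,Q,\C B$ fixed, and error terms may depend on these data.

\begin{Lemma}\label{many_fields}
There are $c_1,c_2>0$, depending only on $D$, such that at least $(c_1+o(1))n(X)$ polynomials of level $Q$ in the box have the following properties:
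\begin{enumerate}
\item $g$ is irreducible modulo every prime dividing $d$,
\item $g$ has three distinct roots modulo every $p\in V$,
\item $\Z[s]$ is the ring of integers of the field $L$ and
\item $\Res_{z=1}\zeta_L(z)\geq c_2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Over every $\F_p$ there is an irreducible cubic of trace zero. So (1) and (2) hold for $(c+o(1))n(X)$ polynomials, where $c>0$ depends only on $d$. Call their set $\C F$. For $f\in\C F$, the order $\Z[s]$ is maximal at the primes dividing $dP$.

It fails to be maximal at another prime $p$ precisely if $p^2\mid g(r)$ and $p\mid g'(r)$ for some $r\in\Z$, a condition that depends only on $r$ modulo $p$. If $p\mid Q$, then $\beta$ allows at most two values of $r$, and each determines $\gamma$ modulo $p^2$. If $p\nmid Q$, we may use $f$ in place of $g$. Then $rf'(r)-f(r)=2r^3-ar^2+1\equiv0$ allows at most three values of $r$ for given $a$, and each determines $b$ modulo $p^2$. So each fixed prime removes a proportion at most $3/p^2$ of $\C F$, and $\sum_{p\geq5}3/p^2<1/2$.

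For $p_0>Q$, the primes $p_0<p\leq X^{8/5}$ together remove
\[
\ll\sum_pX(X^2/p^2+1)\ll X^3/p_0+X^{13/5}
\]
polynomials. If a prime $p>X^{8/5}$ divides the index of $\Z[s]$, then the discriminant $D_L$ is $O(X^{14/5})$. There are $O(X^{14/5})$ such fields \cite{DH}. Each contains $O(\log^2X)$ units whose conjugates are all $O(X)$, and so comes from $O(\log^2X)$ polynomials. Letting $p_0\to\infty$, we see that (3) holds for at least half of $\C F$ when $X$ is large.

By \cite{LOTZ}, there is a $\delta>0$ such that for all but $O(Y^{1/4})$ cubic fields with $|D_L|\leq Y$, the entire function $\zeta_L/\zeta$ has no zero with ${\rm Re}\,z\geq1-\delta$ and $|{\rm Im}\,z|\leq(\log|D_L|)^2$. With $Y\asymp X^6$ the exceptions account for $o(X^3)$ polynomials. For the remaining $f$ satisfying (3), the approximation by a short Euler product \cite{Dai} gives
\[
\log\Res_{z=1}\zeta_L(z)=\sum_{p\leq(\log X)^k}\frac{r_g(p)-1}{p}+O(1).
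\]
Here $r_g(p)$ is the number of roots of $g$ modulo $p$, and $k$ and the implied constant are absolute. The primes in $V$ contribute positively, and those dividing $d$ contribute $O_D(1)$. For the other primes, the functions $r_g(p)$ on $\C F$ are bounded, have mean $1+O(1/p)$, and are pairwise independent up to an error $O(X^{-1/2})$. So their contribution has absolutely bounded mean and variance. By Chebyshev's inequality, (4) removes at most a further quarter of $\C F$ if $c_2$ is small enough.
\end{proof}

The next proposition is the place where the existence of a second unit is used.

\begin{Proposition}\label{selmer}
Consider the polynomials of level $Q$ in the box that satisfy (1)--(3) of Lemma~\ref{many_fields} and for which every unit of norm one in $\Z[s]$ is a square modulo $P$. Their number is at most $(C_1+o(1))4^{-M}n(X)$, with an absolute constant $C_1$.
\end{Proposition}

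\begin{proof}
We first attach a pair of quadratic forms to each such $f$. The units of norm one form a free abelian group of rank two. So there is such a unit $u$ for which neither $u$ nor $ut^{-1}$ is a square in $L$. Let $A$ and $B$ be the Gram matrices of the forms
\[
\Tr\bigl(uxx'/g'(s)\bigr)\quad\text{and}\quad\Tr\bigl(utxx'/g'(s)\bigr)
\]
on $\Z[s]$. As $\Tr(z/g'(s))$ is the coefficient of $s^2$ in $z$, both matrices lie in $\C Y$ and $B\equiv A\pmod Q$. We choose the basis so that $A$ is $-I$ or the matrix $J$ with ones on the antidiagonal and zeros elsewhere. The matrix $A^{-1}B$ has characteristic polynomial $f$. Put $H=\SO(A)$, acting by $h\cdot B=hBh^T$. It suffices to bound, for each of the two choices of $A$, the number of $H(\Z)$-orbits of the matrices $B$ that occur. These matrices satisfy two restrictions.

First, let $p\in V$. As $u$ is a square modulo $p$, the triple $(\F_p^3,A,s)$ is isomorphic to the one obtained from $u=1$. For given $g$ modulo $p$, the matrix of $s$ thus lies in a single orbit of ${\rm O}_3(\F_p)$. This group has order $2p(p^2-1)$ and the stabilizer has order $8$. Hence
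\begin{equation}\label{classes}
\text{$B$ lies in one of at most $4^{-M}\sigma P^5$ residue classes modulo $QP$.}
\end{equation}

Second,
\begin{equation}\label{nondegenerate}
\text{if $x\in\Q^3\setminus\{0\}$ and $x^TAx=0$, then $x^TBx\neq0$ and $x^TAB^{-1}Ax\neq0$.}
\end{equation}
Indeed, otherwise $z=ux^2$ or $z=ut^{-1}x^2$ satisfies $\Tr(z/g'(s))=\Tr(zs/g'(s))=0$, which means $z\in\Q$. Taking norms gives $z^3=N(x)^2$. So $z$ is a square, contrary to the choice of $u$.

Now we count by averaging over $H(\Z)\backslash H(\R)$, as in \cite{BG,SSS}. Over a polynomial with distinct real roots, the map sending a real symmetric $B$ to the characteristic polynomial of $A^{-1}B$ has a fiber consisting of at most three $H(\R)$-orbits, with stabilizers of order four. Lebesgue measure is a constant times the product of Haar measure on these orbits and Lebesgue measure on the coefficients (see \cite{BG}). So there is a test function $\varphi$ such that $\int\varphi\,d\nu'\ll{\rm area}(\C B)$ and $\int_{H(\R)}\varphi(h^{-1}\cdot B/X)\,dh\geq1$ for all our $B$, once $X$ is large. The number of orbits is therefore at most an absolute constant times
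\begin{equation}\label{average}
\int_{H(\Z)\backslash H(\R)}\sum_B\varphi(h^{-1}\cdot B/X)\,dh,
\end{equation}
where $B\in\C Y$ is subject to \eqref{classes} and \eqref{nondegenerate}. By Theorem~\ref{counting}(2) with $m=QP$ and the invariance of $\nu'$, any fixed compact set of $h$ contributes at most $(C'+o(1))4^{-M}n(X)$ with $C'$ absolute. This settles the case $A=-I$.

Let $A=J$. Then $H(\Z)$ is the $(2,4,\infty)$ triangle group and has one cusp. In the cusp, $h$ lies within bounded distance of $\diag(y^{-1},1,y)$ with $y\geq1$, and the measure is $\ll y^{-2}dy$. A matrix contributing to \eqref{average} has $|b_{ij}|\ll Xy^{i+j-4}$. By Theorem~\ref{counting}(3), the range $y_0\leq y\leq X^\eta$ contributes $O(X^3/y_0)$. We claim that the inner sum in \eqref{average} is $O(X^{3+\epsilon})$ for all $y$ and every $\epsilon>0$. Then the range $y>X^\eta$ contributes $o(X^3)$, and letting $y_0\to\infty$ finishes the proof.

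To prove the claim, let $B'$ be the upper left $2\times2$ block of $B$, and put $m=\det B'$ and $v=(b_{13},b_{23})^T$. Applying \eqref{nondegenerate} to the first basis vector gives $b_{11}\neq0$ and $m\neq0$. In particular $y\ll X^{1/2}$. We have
\[
mb_{33}-v^T{\rm adj}(B')\,v=-1.
\]
So $b_{33}$ is determined by $B'$ and $v$, and the entries of $B'$ are coprime. Thus $\Z^2/B'\Z^2$ is cyclic of order $|m|$. The congruence $v^T{\rm adj}(B')v\equiv1\pmod m$ is well defined on this group and has $O(X^\epsilon)$ solutions in it. The columns of $B'$ have entries $O(X)$, so each coset of $B'\Z^2$ contains $O(X^2y/|m|)$ vectors $v$ of the allowed size.

It remains to sum $1/|m|$ over $B'$. For given $b_{12}$ and $m$, the equation $b_{11}b_{22}=m+b_{12}^2$ has $O(X^\epsilon)$ solutions with $b_{22}\neq0$. So these $B'$ contribute $O(X^{1+\epsilon}/y)$. If $b_{22}=0$, then $m=-b_{12}^2$, and these $B'$ contribute $O(X/y^2)$. Multiplying by $X^{2+\epsilon}y$ proves the claim.
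\end{proof}

From now on we fix $M$ with $C_14^{-M}\leq c_1/2$. It depends only on $D$. Call $f$ \emph{good} if it satisfies (1)--(4) of Lemma~\ref{many_fields} and some unit of norm one in $\Z[s]$ is not a square modulo $P$. Every box contains at least $(c_1/2+o(1))n(X)$ good polynomials.

\section{A set of positive density in the lattice}

Let $q_0$ be a multiple of $d$ and $q$ a multiple of $q_0$. Let $V$ be a set of $M$ primes not dividing $q$, with product $P$, and put $Q=qP^2$. The map $t\mapsto(t-1)/Q$ modulo $P^2$ is a homomorphism from $\Gamma(Q)$ onto the matrices of trace zero. So
\[
\Lambda:=\{t\in\Gamma(Q)\mid(t-1)/Q\text{ is diagonal modulo }P^2\}
\]
is a subgroup of index $P^{12}$ in $\Gamma(Q)$. Let $Y$ be the set of those elements of
\begin{equation}\label{finite_group}
\Gamma/\Gamma(q_0P^2)=\Gamma/\Gamma(q_0)\times\prod_{p\in V}\SL_3(\Z/p^2)
\end{equation}
whose components at $V$ are diagonal with entries $\pm1$ and are not all trivial. Then $|Y|\leq n_0:=4^M[\Gamma:\Gamma(q_0)]$. For $y\in Y$, let $Z_y$ be the set of $t\in\Lambda$ that commute with some element of $\Gamma$ in the class $y$.

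\begin{Proposition}\label{key}
There is an $r$, depending only on $D$ and $q_0$, with the following property. For all $g_1,\dots,g_r\in\Lambda$, there are $i\neq j$ and $y\in Y$ with $g_iZ_y\cap g_jZ_y\neq\emptyset$.
\end{Proposition}

\begin{proof}
Let $Z'$ be the set of $t\in\Gamma(Q)$ whose reduced characteristic polynomial is good, and put $Z=Z'\cap\Lambda$. For $t\in Z$, the ring $\Z[s]\subset\C O$ is diagonal modulo $P^2$ and contains an element of $\Gamma$ of even order modulo $P^2$. A power of this element has order two modulo $P^2$. Hence $Z\subset\bigcup_yZ_y$.

Let $\C R$ be the set of real matrices of rank two with three distinct real eigenvalues, and let $T_0$ be the diagonal torus of $\SL_3$. Write $x^3-ax^2+bx$ for the characteristic polynomial of an element of $\C R$. This identifies $\C R$ with $\SL_3(\R)/T_0(\R)\times\{a^2>4b,\ b\neq0\}$. By Weyl's integration formula, $\nu$ is the product of the invariant measure and $j(a,b)\,da\,db$, where $j(a,b)=|b|(a^2-4b)^{1/2}$.

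By Theorem~\ref{counting}(1), there is a sequence of $X$ along which
\[
[\Gamma:\Gamma(Q)]X^{-6}\sum_{t\in Z'}\delta_{t/X}\to\rho'\nu
\quad\text{and}\quad
[\Gamma:\Lambda]X^{-6}\sum_{t\in Z}\delta_{t/X}\to\rho\nu,
\]
with $0\leq\rho,\rho'\leq1$. Both sets are invariant under conjugation by $\Gamma(Q)$, which is ergodic on $\SL_3(\R)/T_0(\R)$ by Moore's theorem. So on $\C R$ the densities $\rho$ and $\rho'$ depend only on $(a,b)$. We now bound them from below, with implied constants depending only on $D$.

Choose a non-negative $\omega\in C_c(\SL_3(\R))$ with $\sum_{\gamma\in\Gamma}\omega(\gamma h)=1$ for all $h$. For a matrix $m=h\diag(\lambda_1,\lambda_2,\lambda_3)h^{-1}$ with $\lambda_1>\lambda_2>\lambda_3$, set $\Omega(m)=\int_{T_0(\R)}\omega(h\tau)\,d\tau$. The sum of $\Omega$ over the $\Gamma$-conjugacy class of an element $t\in Z'$ with real eigenvalues is the covolume of its centralizer. This is a constant times the regulator $R_L$.

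Let $f$ be a good polynomial in a box. By Lemma~\ref{many_fields}(1), $\Z[s]$ embeds in $\C O$. For an ideal $\mathfrak a$ of $\Z[s]$, write $\C O\mathfrak a=\C Ox$. Then $xtx^{-1}\in\Gamma(Q)$, and different ideal classes give different $\Gamma$-conjugacy classes. So by the class number formula, the sum of $\Omega$ over the elements of $Z'$ with polynomial $f$ is
\[
\gg h_LR_L\gg D_L^{1/2}=Q^{-3}X^3\bigl(j(a/X,b/X^2)+o(1)\bigr).
\]
We sum this over the good polynomials in arbitrarily small boxes. Since $[\Gamma:\Gamma(Q)]\gg Q^8$ and $\sigma\gg1$, we obtain $\rho'\gg1$ almost everywhere on $\C R$.

By Lemma~\ref{many_fields}(2), each element of $Z'$ is conjugate in $\Gamma$ to an element of $Z$. So $Z'$ is covered by $\prod_{p\in V}[\SL_3(\Z/p^2):T_0(\Z/p^2)]\leq2^MP^{12}$ conjugates of $Z$. They all have the same limit measure on $\C R$. Hence $\rho\geq2^{-M}\rho'\geq c$ on $\C R$, for a $c>0$ depending only on $D$.

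Choose $r>n_0/c$. The set $\C U=\bigcap_ig_i\C R$ is open in the set of matrices of rank two. It is not empty: take $m_0$ of rank one with $\tr(g_i^{-1}m_0)\neq0$ for all $i$, and perturb it to a generic matrix of rank two. On $\C U$, each of the subsets $g_iZ$ of $\Lambda$ has limit measure at least $c\nu$, while $\Lambda$ has limit measure $\nu$. So some element of $\Lambda$ lies in $g_iZ$ for more than $n_0$ indices $i$. Two of these indices use the same $y$.
\end{proof}

\section{Characters of the ultrapower}

Fix a multiple $q_0$ of $d$ and a non-principal ultrafilter on $\mathbb N$. Until the proof of Proposition~\ref{vanishing} is complete, we replace every object by its ultrapower without changing the notation. Thus integers, primes, finite sets of primes, number fields and congruence subgroups are ultraproducts of such objects, and theorems about them are applied coordinatewise. A number is called \emph{bounded} if it is an ordinary natural number. Characters, however, are arbitrary homomorphisms to the ordinary group $\R/\Z$, and generated subgroups consist of products of bounded length.

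\begin{Proposition}\label{vanishing}
For every multiple $q$ of $q_0$, there is a multiple $q'$ of $q$ such that every character of $\Gamma(q)$ that is invariant under conjugation by $\Gamma(q_0)$ vanishes on $\Gamma(q')$.
\end{Proposition}

We fix $q$ and such a character $\chi$. Let $S$ be the set of prime divisors of $q$. For an integer $m$ with the same prime divisors, put
\[
K_S(m):=\prod_{\ell\in S}K_\ell(m),\qquad \C G(m):=\{x\in G(\Q)\mid x\in K_\ell(m)\text{ for all }\ell\in S\}.
\]
For $x\in G(\Q)$, set $\chi_x(t)=\chi(x^{-1}tx)$ and $\delta_x=\chi_x-\chi$. The character $\delta_x$ is defined on $G(\Q)\cap U_x$, where $U_x=K(q)\cap xK(q)x^{-1}$. Those $x$ for which $\delta_x$ vanishes on some congruence subgroup form a group $\C J\supset\Gamma(q)$.

For $p\notin S$, let $a_p\in G(\A_f)$ be $\diag(p,1,p^{-1})$ at $p$ and trivial elsewhere. By strong approximation, $G(\Q)\cap K(q)a_pK(q)$ is a single double coset of $\Gamma(q)$. Call $p$ \emph{admissible} if this double coset lies in $\C J$.

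\begin{Lemma}\label{admissible}
All but a bounded number of primes $p\notin S$ are admissible.
\end{Lemma}

\begin{proof}
Let $r$ and $n_0$ be the bounded numbers of the previous section and put $e=rn_0$. We show that every set $V$ of $M$ primes $p\notin S$ with $p>e^2$ contains an admissible prime.

Choose a maximal family $g_1,g_2,\dots\in\Lambda$ such that no $g_j^{-1}g_i$ with $i\neq j$ lies in a group $\langle Z_y\rangle$. By Proposition~\ref{key}, it has fewer than $r$ members. So $\Lambda$ is covered by at most $e$ cosets of the groups $\langle Z_y\rangle$. By Neumann's lemma \cite{Neu}, there is a $y\in Y$ with $[\Lambda:\langle Z_y\rangle]\leq e$.

For $p\in V$, choose $x_p\in G(\Q)\cap a_pK(q)$. Consider the group of characters of $\Gamma(Q)$ generated by the $\chi_{\gamma x_p}$ with $\gamma\in\Gamma$ and $p\in V$. Let $W$ be its quotient by the characters that vanish on some congruence subgroup. The group $\Gamma$ acts on $W$ by conjugation. Since $x_p^{-1}\Gamma(q_0P^2)x_p\subset\Gamma(q_0)$, the action factors through \eqref{finite_group}. Every character of the form $y\psi-\psi$ vanishes on $Z_y$, and at most $e$ characters of $\Lambda$ do so. Hence
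\[
|(y-1)W|\leq e.
\]

Choose $p\in V$ and indices $i,j$ for which the $i$-th and $j$-th diagonal entries of $y$ differ at $p$. Then $[y,e_{ij}(z)]=e_{ij}(-2z)$ in $\SL_3(\Z/p^2)$. So for every element $n=e_{ij}(z)$ of this root group, $(n-1)W$ has order at most $e^2$. Put $k=(e^2)!$. Then $n^k$ acts trivially on $(n-1)W$, so $(n^k-1)^2=0$ and $n^{k^2}-1=k(n^k-1)=0$ on $W$. As $p>e^2$, every element of the root group is a $k^2$-th power in it. So the root group acts trivially on $W$, and so does its normal closure $\SL_3(\Z/p^2)$.

Take $\gamma\in\Gamma(Q/p^2)$ congruent modulo $p^2$ to a signed permutation matrix exchanging the last two coordinates. It acts trivially on $W$, so $x_p^{-1}\gamma x_p\in\C J$. This element lies in $K(q)\diag(1,p^{-1},p)K(q)=K(q)a_pK(q)$. Thus $p$ is admissible.
\end{proof}

Next, we make the subgroup on which $\delta_x$ vanishes explicit. For $\ell\in S$, the Lie algebra of $G(\Q_\ell)$ is simple. So there are $k_1,\dots,k_8\in K_\ell(q)$ for which $(z_i)\mapsto\prod_i[k_i,z_i]$ is a submersion at the identity. Hence we can fix a multiple $q_1$ of $q$, with the same prime divisors and independent of $\chi$, such that every element of $K_S(q_1)$ is a product of eight commutators of $K_S(q)$.

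Call a maximal torus of $G$ over $\Q_\ell$, for $\ell\notin S$, \emph{integrally split} if it is conjugate to $T_0$ under $K_\ell$.

\begin{Lemma}\label{one_prime}
Let $p$ be admissible, $k\in K_p$ and $x\in G(\Q)\cap ka_pK(q)$. Let $t\in\Gamma(q_1)$ lie in $kT_0k^{-1}$ at $p$ and satisfy $t\equiv1\pmod p$. Then $\delta_x(t)=0$.
\end{Lemma}

\begin{proof}
As $\delta_x$ vanishes on a congruence subgroup, it extends to a character of $U_x$ by strong approximation. So it suffices to write $t$ as a bounded product of commutators in $U_x$, and this can be done one prime at a time. At $S$ it holds by the choice of $q_1$. At $\ell\notin S\cup\{p\}$, every element of $\SL_3(\Z_\ell)$ is a product of a uniformly bounded number of elementary matrices, and these are commutators.

At $p$ we may assume $k=1$. The group $K_p\cap a_pK_pa_p^{-1}$ contains $T_0(\Z_p)$, $e_{12}(p\Z_p)$, $e_{21}(\Z_p)$, $e_{23}(p\Z_p)$ and $e_{32}(\Z_p)$. Each of these elementary matrices is a commutator with a diagonal matrix. For $u\equiv1\pmod p$, we now use
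\[
\diag(u,u^{-1},1)=e_{21}(-u^{-1})\,e_{12}(u-1)\,e_{21}(1)\,e_{12}(u^{-1}-1)
\]
and the same identity in the last two coordinates.
\end{proof}

The following form of Dirichlet's theorem replaces many primes by one.

\begin{Lemma}\label{dirichlet}
Let $T$ be the norm one torus of a cubic subfield of $D$, with Galois closure $E$. Let $\Sigma$ be a finite set of primes at which $T$ splits, let $\xi\in\prod_{\ell\in\Sigma}T(\Q_\ell)$ and let $m\geq1$. Then there is a ray class of $E$, for a modulus without real places, with the following property. For all but finitely many primes $\mathfrak P\mid p$ of degree one in this class, $T=kT_0k^{-1}$ at $p$ for some $k\in K_p$, and
\[
\xi=z\,\xi_{\mathfrak P}\,\kappa\qquad\text{with }z\in T(\Q),\quad\xi_{\mathfrak P}=ka_pk^{-1},\quad\kappa\in T(\A_f)\cap K(m).
\]
\end{Lemma}

\begin{proof}
Compose a coroot of $T$, defined over $E$, with the norm from $E$ to $\Q$. This gives a $\Q$-homomorphism $\mu\colon R_{E/\Q}\mathbb G_m\to T$. The Galois group contains a $3$-cycle, so the conjugates of the coroot generate the cocharacter lattice. Hence $\mu$ is surjective on $\Q_\ell$-points for $\ell\in\Sigma$, and $\xi=\mu(\theta)$ for a finite idele $\theta$ of $E$.

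Choose a modulus whose group $U$ of unit ideles satisfies $\mu(U)\subset K(m)$, and take the ray class of $\theta$. For an unramified $\mathfrak P$ of degree one in this class, we have $\theta\in E^\times\varpi U$, where $\varpi$ is $p$ at $\mathfrak P$ and $1$ elsewhere. Now apply $\mu$. The element $\mu(\varpi)$ is the value of a coroot at $p$, and $T$ is integrally split at all but finitely many of the primes where it splits.
\end{proof}

\begin{Proposition}\label{invariance}
Let $\Sigma$ be a finite set of primes outside $S$ and let $T_\ell$, $\ell\in\Sigma$, be integrally split tori. Let $\xi\in\prod_{\ell\in\Sigma}T_\ell(\Q_\ell)$ and $x\in G(\Q)\cap\xi K(q)$. Then there is an integer $m$, composed of primes in $\Sigma$, such that $\delta_x(t)=0$ for every $t\in\Gamma(q_1)$ that is congruent modulo $m$ to an element of $\prod_{\ell\in\Sigma}(T_\ell\cap K_\ell)$. In particular, $\delta_x$ vanishes on $\Gamma(q_1m)$.
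\end{Proposition}

By the Cartan decomposition, this applies to every $x\in\C G(q)$.

\begin{proof}
Let $\kappa\in\prod(T_\ell\cap K_\ell)$ have regular components. Let $\C C$ be the set of $t\in\Gamma(q_1)$ congruent to $\kappa$ modulo $m$, where $m$ is a sufficiently high power of the product of $\Sigma$. For $1\neq t\in\C C$, the centralizer $T$ of $t$ is then conjugate to $T_\ell$ at each $\ell\in\Sigma$ by an element of $K_\ell\cap\xi_\ell K_\ell\xi_\ell^{-1}$. So $xK(q)=\xi'K(q)$ for some $\xi'\in\prod_{\ell\in\Sigma}T(\Q_\ell)$.

Apply Lemma~\ref{dirichlet} to $\xi'$ and the integer $q$. Let $\mathfrak P\mid p$ be one of the resulting primes, with $p$ admissible. Then $z^{-1}x\in\xi_{\mathfrak P}K(q)$, and $z$ commutes with $t$. So Lemma~\ref{one_prime} gives, for every integer $n$,
\begin{equation}\label{powers}
\delta_x(t^n)=\delta_{z^{-1}x}(t^n)=0\qquad\text{if }t^n\equiv1\pmod p.
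\end{equation}
By Lemma~\ref{admissible}, admissibility excludes only finitely many $\mathfrak P$.

Assume first that $t$ has a negative real eigenvalue. Its eigenvalues $\lambda_1,\lambda_2,\lambda_3\in E$ have product $1$. So $E$ is totally real, and exactly two of the $\lambda_i$ are negative at each real place. Let $F$ be the ray class field for the modulus in Lemma~\ref{dirichlet}. In the abelian extension $F(\sqrt{-1},\sqrt{\lambda_1},\sqrt{\lambda_2})/E$, the complex conjugations are trivial on $F$. They act on the three square roots by the signs $(-,+,-)$, $(-,-,+)$ and $(-,-,-)$, and these generate all eight sign changes.

By Chebotarev's theorem, we can thus choose $\mathfrak P$ in the required class so that $-1$ is a non-square and $\lambda_1,\lambda_2$ are squares modulo $\mathfrak P$. Then $k=(p-1)/2$ is odd and $t^k\equiv1\pmod p$. Next, choose $\mathfrak P'\mid p'$ of degree one whose Frobenius in $F(\mu_k)/E$ is that of $\mathfrak P$ times a complex conjugation. It lies in the same ray class and $p'\equiv-p\equiv-1\pmod k$. So $k$ and $p'-1$ are coprime, and $t^{p'-1}\equiv1\pmod{p'}$. Writing $1=ik+j(p'-1)$ and using \eqref{powers} twice, we get
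\[
\delta_x(t)=\delta_x(t^{ik})+\delta_x(t^{j(p'-1)})=0.
\]

Now let $t_0\in\Gamma(q_1m)$. As $t_0$ is not a negative scalar, there is a real matrix $m_0$ of rank one with $\tr m_0<0$ and $\tr(t_0m_0)<0$. By Theorem~\ref{counting}(1), positive multiples of elements of the coset $\C C$ come arbitrarily close to $m_0$. So there is a $t\in\C C$ such that both $t$ and $t_0t\in\C C$ have a negative eigenvalue. Hence $\delta_x(t_0)=0$, and it follows that $\delta_x$ vanishes on all of $\C C$. We have shown that $\delta_x$ is constant on the cosets of $\Gamma(q_1m)$ for some $m$ and vanishes near every regular $\kappa$. The regular $\kappa$ are dense, so this finishes the proof.
\end{proof}

\section{Extending characters to rational points}

Let $R$ be the ring of finite adeles without the components in $S$. Put $H=\SL_3(R)$, $K^S(m)=\prod_{\ell\notin S}K_\ell(m)$ and $K^S=K^S(1)$. We view $\C G:=\C G(q_1)$ as a dense subgroup of $H$, so that $\C G\cap K^S(m)=\Gamma(q_1m)$ for $m$ prime to $q$.

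\begin{Lemma}\label{splitting}
A central extension of $H$ splits if the preimage of $T_0(R)$ is abelian.
\end{Lemma}

\begin{proof}
The ring $R$ is an algebra over the ordinary field of rational numbers. It satisfies the primitive criterion: a polynomial of bounded degree whose coefficients generate the unit ideal takes a unit value. Indeed, such a polynomial is non-zero over each $\Q_\ell$, and it takes a value in $\Z_\ell^\times$ on $\Z_\ell$ for almost all $\ell$.

For such rings, the Steinberg group ${\rm St}_3(R)$ has no non-split central extension \cite[Section~5]{Stein}. It maps onto $\SL_3(R)$, with kernel generated by the symbols $[h_{12}(u),h_{13}(v)]$ for $u,v\in R^\times$ \cite{vdK}. So ${\rm St}_3(R)\to H$ lifts to the extension, and by hypothesis the lift kills the kernel.
\end{proof}

\begin{Proposition}\label{extension}
The restriction of $\chi$ to $\Gamma(q_1)$ extends to a character of $\C G$.
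\end{Proposition}

\begin{proof}
For $h\in H$ and $m$ prime to $q$, consider the functions $\phi\colon\C G\cap hK^S(m)\to\R/\Z$ with $\phi(xt)=\phi(x)+\chi(t)$ for all $t\in\Gamma(q_1m)$. Identify two such functions if they agree for some more divisible $m$. The resulting \emph{germs at $h$} form a torsor under $\R/\Z$. For germs $\phi$ at $h$ and $\phi'$ at $h'$, define a germ at $hh'$ by $xx'\mapsto\phi(x)+\phi'(x')$, for $x$ and $x'$ close to $h$ and $h'$. This is well defined, because $xt\cdot x't'=xx'\cdot(x'^{-1}tx')t'$ and $\delta_{x'}(t)=0$ for $t$ close to $1$ by Proposition~\ref{invariance}. So the germs form a central extension $\hat H$ of $H$ by $\R/\Z$.

This extension has two partial splittings. For $x\in\C G$, let $\sigma_1(x)$ be the germ at $x$ with value $0$ at $x$. For $k\in K^S$, let $\sigma_2(k)$ be the germ of $\chi$ at $k$. On $\Gamma(q_1)$ we have $\sigma_2=\sigma_1+\chi$.

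For commuting $h,h'\in H$, let $c(h,h')\in\R/\Z$ be the commutator of their lifts. It is invariant under conjugation and bimultiplicative on abelian subgroups. It vanishes in the following three cases.
\begin{enumerate}
\item Both elements lie in $\C G$, or both lie in $K^S$. This follows from the splittings.
\item The elements are supported on disjoint sets of primes. They then lie in two commuting perfect subgroups of $H$, and the preimages of such subgroups commute.
\item The elements are $\xi$, supported on a finite set $\Sigma$, and $\kappa\in K^S$, where $\xi_\ell$ and $\kappa_\ell$ lie in a common integrally split torus for each $\ell\in\Sigma$. To see this, take $x\in\C G$ close to $\xi$ and $t\in\Gamma(q_1)$ close to $\kappa$. Evaluating the two products of germs at $tx=x(x^{-1}tx)$ gives $c(\xi,\kappa)=\pm\delta_x(t)$. This is zero by Proposition~\ref{invariance}.
\end{enumerate}

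We claim that $c(\xi,\xi')=0$ for all $\xi,\xi'\in T_0(R)$. By (1) and (3), we may assume that both are supported on a finite set $\Sigma$. Let $T$ be the centralizer of a non-trivial element of $\Gamma$ that is close to a regular diagonal element at $\Sigma$. Then $T$ is integrally split at $\Sigma$. After conjugation in $K^S$, we may assume $\xi,\xi'\in\prod_{\ell\in\Sigma}T(\Q_\ell)$. Lemma~\ref{dirichlet} with $m=q_1$ gives
\[
z=\xi\,\xi_{\mathfrak P}^{-1}\kappa^{-1},\qquad z'=\xi'\,\xi_{\mathfrak P'}^{-1}\kappa'^{-1},
\]
where $z,z'\in T(\Q)\cap\C G$, and $\mathfrak P,\mathfrak P'$ lie over distinct primes outside $S\cup\Sigma$. Project these equations to $H$ and expand $c(z,z')=0$. Every term other than $c(\xi,\xi')$ vanishes by (1), (2) or (3). This proves the claim.

By Lemma~\ref{splitting}, there is a splitting $\tau\colon H\to\hat H$. As $K^S$ is perfect, $\tau$ agrees with $\sigma_2$ on $K^S$. So $\tau-\sigma_1$ is a character of $\C G$ that equals $\chi$ on $\Gamma(q_1)$.
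\end{proof}

\section{Commutators in the division algebra}

We denote the character of $\C G$ from Proposition~\ref{extension} by $\chi$ as well. In this section, closeness refers to the topology at the primes in $S$. For $m$ with prime divisors $S$, let $\C D(m)$ be the group of those $y\in D^\times$ that lie in $1+m(\C O\otimes\Z_\ell)$ for all $\ell\in S$. Thus $\C G(m)=\C D(m)\cap G(\Q)$.

\begin{Lemma}\label{multinorm}
The character $\chi$ is invariant under conjugation by $\C D(3q_1)$.
\end{Lemma}

\begin{proof}
For $y\in\C D(q_1)$, the character $\delta_y(t)=\chi(y^{-1}ty)-\chi(t)$ of $\C G$ depends only on $\Nrd y$. Let $y\in\C D(3q_1)$, $m=\Nrd y$ and $1\neq t\in\C G$. Put $L=\Q(t)$, with Galois closure $E$. Choose a finite set $\Sigma$ of primes outside $S$, such that outside $S\cup\Sigma$ the number $m$ is a unit and $L$ is unramified. Enlarge $\Sigma$ so that $\Q$ is the only subfield of $E$ in which all its primes split completely.

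For $\ell\in\Sigma$, there is a $t_1\in\SL_3(\Q_\ell)$ such that $t_1$ and $t_1^{-1}t$ both have eigenvalues of distinct absolute values. Indeed, choose a basis in which the principal minors of $t$ are non-zero, and take $t_1$ diagonal with entries of very different sizes. This is an open condition. So we can write $t=t_1t_2$ with $t_1,t_2\in\C G$ generating cubic fields in which $\Sigma$ splits completely. Let $L'$ be a compositum of these two fields. Its Galois closure meets $E$ in $\Q$.

By \cite[Theorem~1]{DW}, this disjointness implies that the equation
\[
N_{L/\Q}(z)\,N_{L'/\Q}(z')=m
\]
satisfies the Hasse principle and weak approximation. It is solvable at $\Sigma$ because $L'$ splits there, and at infinity because $L$ has odd degree. Outside $S\cup\Sigma$ it is solvable because units are norms from unramified extensions. At $\ell\in S$ it has the solution $z=m^{1/3}\in1+q_1\Z_\ell$, $z'=1$. So there is a global solution for which $z$ and the elements $z_i=N_{L'/\Q(t_i)}(z')$ lie in $\C D(q_1)$. As $\Nrd(z^{-1}y)=\Nrd z_1=\Nrd z_2$, we obtain
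\[
\delta_y(t)=\delta_{z^{-1}y}(t)=\delta_{z_1}(t_1)+\delta_{z_2}(t_2)=0.\qedhere
\]
\end{proof}

\begin{Lemma}\label{pairing}
There is a multiple $q_2$ of $3q_1$, with prime divisors $S$ and independent of $\chi$, such that $\chi([x,y])=0$ for all $x,y\in\C D(q_2)$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{multinorm}, the function $\chi([x,y])$ on $\C D(3q_1)^2$ is bimultiplicative and depends only on $\Nrd x$ and $\Nrd y$. Choose $\theta_0\in3q_1\C O$ outside $\Q$. Let $m_+$ and $m_-$ be rational numbers close to $\Nrd(1+\theta_0)$ and $\Nrd(1-\theta_0)$. Changing two coefficients of the characteristic polynomial of $\theta_0$ slightly, we get a rational cubic whose root $\theta$ satisfies $N(1\pm\theta)=m_\pm$.

For each $\ell\in S$, this cubic is the characteristic polynomial of an element of $\Q_\ell[\theta_0]$ close to $\theta_0$. Since $S$ contains the ramified primes, $\Q(\theta)$ embeds in $D$. By the Skolem--Noether theorem and weak approximation in $D^\times$, we may take $\theta\in D$ close to $\theta_0$. The elements $1+\theta$ and $1-\theta$ commute. Hence $\chi([x,y])=0$ whenever $x$ is close to $1+\theta_0$ and $y$ is close to $1-\theta_0$. The lemma follows by bimultiplicativity.
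\end{proof}

\begin{Lemma}\label{quadric}
The set of commutators of elements of $\C D(q_2)$ contains a coset of $\C G(q')$ for some multiple $q'$ of $q_2$ with prime divisors $S$.
\end{Lemma}

\begin{proof}
Choose $x_0,y_0\in\C D(q_2)$ with $g_0=[y_0,x_0]\neq1$. For $x\in D$, let $x^\#$ be its adjugate, so that $e(x)=\tr(x^\#)$ is the linear coefficient of its reduced characteristic polynomial. For $1\neq g\in G(\Q)$, the elements $x$ and $gx$ have the same characteristic polynomial precisely if
\[
\tr((g-1)x)=0\quad\text{and}\quad\tr\bigl(x^\#(g^{-1}-1)\bigr)=0.
\]
The substitution $x\mapsto(g^{-1}-1)x$ turns the second expression into $\Nrd(g^{-1}-1)e(x)$. The quadratic form $e$ is non-degenerate of signature $(4,5)$. So the two equations define the zero set $X_g$ of an indefinite rational quadratic form of rank at least seven in eight variables. Its smooth locus has rational points, satisfies weak approximation and is dense in $X_g(\Q_\ell)$ for every $\ell$.

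We have $x_0\in X_{g_0}$. Choose a smooth point of $X_{g_0}$ close to $x_0$. By the implicit function theorem and weak approximation, for all $g\in G(\Q)$ close to $g_0$ there is an $x\in X_g(\Q)$ close to $x_0$. Then $x\notin\Q$. By the Skolem--Noether theorem, the solutions $y\in D$ of $yx=gxy$ form a $\Q$-vector space of dimension three, as they do for $(x_0,g_0)$. Kernels of constant dimension vary continuously, so this space contains a $y$ close to $y_0$. Then $x,y\in\C D(q_2)$ and $g=[y,x]$.
\end{proof}

By the last two lemmas, $\chi$ vanishes on a coset of $\C G(q')$ and hence on $\Gamma(q')$. As $q'$ does not depend on $\chi$, this proves Proposition~\ref{vanishing}. We now return to ordinary objects and mark ultrapowers by a star.

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\C O$ and a multiple $q_0$ of $d$ with $\Gamma(q_0)\subset\Delta\subset\Gamma$. For a multiple $q$ of $q_0$, let $C(q)$ be the set of all $[\gamma,x]$ with $\gamma\in\Gamma(q_0)$ and $x\in\Gamma(q)$. It contains $1$ and is closed under inverses. We claim that there is a $w_0$ such that for every $q$, the set $C(q)^{w_0}$ contains a congruence subgroup.

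Otherwise there are $q^{(1)},q^{(2)},\dots$ such that $C(q^{(i)})^i$ contains no congruence subgroup. Let $q\in{}^*\Z$ be the class of this sequence. Characters separate the points of the abelian group ${}^*\Gamma(q)/\langle{}^*C(q)\rangle$. So Proposition~\ref{vanishing} gives a $q'$ with ${}^*\Gamma(q')\subset\bigcup_{k\in\mathbb N}{}^*C(q)^k$. Ultrapowers are countably saturated, so ${}^*\Gamma(q')\subset{}^*C(q)^k$ for a single $k\in\mathbb N$. Then $C(q^{(i)})^k$ contains a congruence subgroup for infinitely many $i$, a contradiction.

Now let $N$ be given and choose $q$ with $\Gamma(q)\subset N$. Then $\Gamma(q')\subset C(q)^{w_0}\subset[\Delta,N]$ for some $q'$, which proves (1). By Nikolov and Segal \cite{NS}, there is a function $g$ with the following property: if $F$ is a finite group with $k$ generators and $F_0$ is normal in $F$, then every element of $[F,F_0]$ is a product of $g(k)$ commutators of an element of $F$ with an element of $F_0$. The lattice $\Delta$ has a finite number $k$ of generators. Applying this to $F=\Delta/\Gamma(q')$ and $F_0=N/\Gamma(q')$ proves (2) with $w=w_0+g(k)$.
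\end{proof}

\begin{proof}[Proof of Corollary~\ref{words}]
By Theorem~\ref{main} and induction, each term of the derived series of ${}^*\Delta$ contains ${}^*\Gamma(q)$ for an ordinary integer $q$. The quotient of ${}^*\Delta$ by the subgroup generated by the values of $v$ is solvable. So this subgroup contains such a ${}^*\Gamma(q)$. By saturation, every element of $\Gamma(q)$ is a product of a bounded number of values of $v^{\pm1}$. As $\Delta/\Gamma(q)$ is finite, $v$ has finite width.
\end{proof}

\section*{Closing remarks}

Avni and Meiri \cite{AM} conjecture that conjugacy classes have uniformly bounded width in lattices such as $\Delta$. For every set $\C S$ that normally generates $\Delta$, Theorem~\ref{main} gives
\[
\|\Delta\|_{\C S}\leq|\Delta/[\Delta,\Delta]|+w\cdot\sup_{x,y\in\Delta}\|[x,y]\|_{\C S},
\]
where $\|\cdot\|_{\C S}$ is the word norm of the conjugates of $\C S$. So strong boundedness of $\Delta$ in the sense of \cite{KLM,Trost} reduces to bounding single commutators. Our method does not reach this. It uses that a character vanishing on a set of positive density vanishes on a subgroup of bounded index. For a non-abelian quotient of the ultrapower, the same approach would need the conclusion of Section~\ref{sec_fields} for the characteristic polynomials of short products of conjugates of $\C S$, and we cannot prove it for this thin family.

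Theorem~\ref{main} is false for indefinite quaternion algebras over $\Q$, whose lattices are Fuchsian. In that case the centralizer of a hyperbolic element has rank one, and the unit $u$ in Proposition~\ref{selmer} need not exist.

\begin{thebibliography}{99}
\bibitem{AM19} N. Avni and C. Meiri, \emph{Words have bounded width in $\SL(n,\Z)$}, Compos. Math. 155 (2019).
\bibitem{AM} N. Avni and C. Meiri, \emph{Conjugacy width in uniform higher rank arithmetic groups of orthogonal type}, arXiv:2304.13173.
\bibitem{AM25} N. Avni and C. Meiri, \emph{Bounded generation for $\SL_n(\Lambda)$}, arXiv:2504.15383.
\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and ${\rm Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967).
\bibitem{BO} Y. Benoist and H. Oh, \emph{Effective equidistribution of $S$-integral points on symmetric varieties}, Ann. Inst. Fourier 62 (2012).
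\bibitem{BG} M. Bhargava and B. Gross, \emph{The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point}, in: Automorphic representations and $L$-functions, Tata Inst. Fund. Res., 2013.
\bibitem{BM} M. Burger and N. Monod, \emph{Bounded cohomology of lattices in higher rank Lie groups}, J. Eur. Math. Soc. 1 (1999).
\bibitem{CK} D. Carter and G. Keller, \emph{Bounded elementary generation of $\SL_n(\C O)$}, Amer. J. Math. 105 (1983).
\bibitem{CRRZ} P. Corvaja, A. Rapinchuk, J. Ren and U. Zannier, \emph{Non-virtually abelian anisotropic linear groups are not boundedly generated}, Invent. Math. 227 (2022).
\bibitem{Dai} R. Daileda, \emph{Non-abelian number fields with very large class numbers}, Acta Arith. 125 (2006).
\bibitem{DH} H. Davenport and H. Heilbronn, \emph{On the density of discriminants of cubic fields II}, Proc. Roy. Soc. London A 322 (1971).
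\bibitem{DW} C. Demarche and D. Wei, \emph{Hasse principle and weak approximation for multinorm equations}, Israel J. Math. 202 (2014).
\bibitem{ER} I. Erovenko and A. Rapinchuk, \emph{Bounded generation of $S$-arithmetic subgroups of isotropic orthogonal groups over number fields}, J. Number Theory 119 (2006).
\bibitem{EM} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).
\bibitem{vdK} W. van der Kallen, \emph{The $K_2$ of rings with many units}, Ann. Sci. \'Ecole Norm. Sup. (4) 10 (1977).
\bibitem{KLM} J. K\k{e}dra, A. Libman and B. Martin, \emph{Strong and uniform boundedness of groups}, J. Topol. Anal. 15 (2023).
\bibitem{LOTZ} R. Lemke Oliver, J. Thorner and A. Zaman, \emph{An approximate form of Artin's holomorphy conjecture and non-vanishing of $L$-functions}, Invent. Math. 235 (2024).
\bibitem{Mau} F. Maucourant, \emph{Homogeneous asymptotic limits of Haar measures of semisimple linear groups and their lattices}, Duke Math. J. 136 (2007).
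\bibitem{Morris} D. W. Morris, \emph{Bounded generation of $\SL(n,A)$ (after D. Carter, G. Keller, and E. Paige)}, New York J. Math. 13 (2007).
\bibitem{Neu} B. H. Neumann, \emph{Groups covered by finitely many cosets}, Publ. Math. Debrecen 3 (1954).
\bibitem{NS} N. Nikolov and D. Segal, \emph{On finitely generated profinite groups I: strong completeness and uniform bounds}, Ann. of Math. 165 (2007).
\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem{Reiner} I. Reiner, \emph{Maximal orders}, Academic Press, 1975.
\bibitem{SSS} A. Shankar, A. Siad and A. Swaminathan, \emph{Counting integral points on symmetric varieties with applications to arithmetic statistics}, arXiv:2304.01050.
\bibitem{Stein} M. Stein, \emph{Generators, relations and coverings of Chevalley groups over commutative rings}, Amer. J. Math. 93 (1971).
\bibitem{Tavgen} O. Tavgen, \emph{Bounded generability of Chevalley groups over rings of $S$-integer algebraic numbers}, Izv. Akad. Nauk SSSR Ser. Mat. 54 (1990).
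\bibitem{Trost} A. Trost, \emph{Explicit strong boundedness for higher rank symplectic groups}, arXiv preprint, 2020.
\end{thebibliography}

\end{document}
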